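# On necessary and sufficient conditions for sharp oracle inequalities in high-dimensional linear models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study data-driven regularization in the Gaussian linear model $Y=A\theta+\sigma\xi$ when the candidate smoothers are not ordered, and need not commute or be countable. Given an arbitrary collection of subspaces, the oracle may use any smoother whose spectral subspaces belong to the collection. We show that its prediction risk can be attained with leading constant arbitrarily close to one if and only if the union of the subspaces of dimension at most $D$ has, around every point, nearly the Gaussian width of a single $D$-dimensional subspace. The result is nonasymptotic and dimension free. The condition is also equivalent to exact minimax adaptation over balls, and to the minimal penalty having slope one. One ingredient holds for the estimation risk, however ill-posed $A$ is: for any set of candidates and any penalty balancing the excess risks, an averaged least squares estimator satisfies an oracle inequality with twice this penalty and no remainder.

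## 1. Introduction and main results

Suppose that we observe
$$Y=A\theta+\sigma\xi,$$
where $A$ is a known $(m\times n)$-matrix of rank $n$, $\xi$ is a standard Gaussian vector and $\sigma>0$ is known. Let $\lambda(k)$ and $\psi_k$ be the eigenvalues and eigenvectors of $A^\top A$. Nothing is assumed about them. The least squares estimate is a sufficient statistic, and
$$\hat\theta_0=\theta+\sigma\zeta,\qquad \zeta\sim\mathcal N(0,\Sigma),\quad \Sigma=(A^\top A)^{-1}.$$

We consider the estimation risk $\mathbf E\|\hat\theta-\theta\|^2$ and the prediction risk $\mathbf E\|A(\hat\theta-\theta)\|^2$. With $\mu=\Sigma^{-1/2}\theta$ and $y=\Sigma^{-1/2}\hat\theta_0$, the latter is the risk $\mathbf E\|\hat\mu-\mu\|^2$ in the model
$$y=\mu+\sigma\xi, \tag{1.1}$$
where from now on $\xi$ is standard Gaussian in $\mathbb R^n$.

A linear regularization method replaces $y$ by $Hy$. For example, the Tikhonov penalty $\alpha\langle\theta,B\theta\rangle$ gives $H=(I+\alpha\Sigma^{1/2}B\Sigma^{1/2})^{-1}$. Given a family of such smoothers, one would like to do nearly as well as its best member.

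Two kinds of conditions are known to make this possible. The first is *order*, which holds when $B$ is fixed and only $\alpha$ varies. It was introduced by Kneip (1994), whose remainder was improved by Chernousova, Golubev and Krymova (2013) and reduced to $C\sigma^2$ by Bellec and Yang (2020). Golubev (2010), following Cavalier and Golubev (2006), treated the estimation risk of ordered smoothers for an arbitrary spectrum. The second is *counting*: the family should have few members of each size. See Li (1987), Cavalier et al. (2002), Leung and Barron (2006), Birgé and Massart (2007), Dalalyan and Salmon (2012) and Bellec (2018).

Both kinds of conditions are only sufficient. The lower bounds of Bellec (2018) and Peng (2026) concern specially constructed families. Entropy characterizations such as that of Yang and Barron (1999) lose constant factors, so they cannot decide whether the leading constant is one. Our aim is to replace order and counting by a condition that is also necessary.

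We start from the idea of balancing excess risks [Golubev (2010)], in a form that requires no structure. Let $p:\mathbb R^n\to[0,\infty]$ be a lower semicontinuous penalty, not identically infinite. The candidates are the vectors $u$ with $p(u)<\infty$.

**Definition 1.** The penalty $p$ is *balanced* if for all $x\in\mathbb R^n$ and $s>0$,
$$\mathbf E\sup_u\big\{2s\langle\zeta,u-x\rangle-\|u-x\|^2-s^2p(u)\big\}\le0. \tag{1.2}$$

Thus, whatever the signal $x$ and the noise level $s$, the minimum of the penalized empirical risk is on average no smaller than the empirical risk of the true signal.

For $b>0$, let $\hat u_b(z)$ be a measurable minimizer of $\|z-u\|^2+b\sigma^2p(u)$. Fix a shrinkage factor $t\in(0,1]$ and put $a=2/(2-t)$. Let $\zeta'\sim\mathcal N(0,\Sigma)$ and $\tau\geq0$ be independent of each other and of the data, with
$$\mathbf P(\tau>s)=\exp\Big\{-\int_0^s\frac{dv}{a[1+(1-t)v]}\Big\}.$$
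Define
$$\hat\theta_t=t\,\mathbf E\big[\hat u_{a+\tau}(\hat\theta_0+\sigma\sqrt\tau\,\zeta')\mid\hat\theta_0\big].$$
For $t=1$, the variable $\tau$ is exponential with mean 2. Averaging a selection rule over perturbed data goes back to Breiman (1996). This particular law of $\tau$ makes the following exact bound possible.

**Theorem 1.** *Let $p$ be balanced. For every $A$ and every $\theta\in\mathbb R^n$,*
$$\mathbf E\|\hat\theta_1-\theta\|^2\le\mathbf E\min_u\big\{\|\hat\theta_0-u\|^2+2\sigma^2p(u)\big\}-\sigma^2\operatorname{tr}\Sigma. \tag{1.3}$$
*If $p(\beta u)=p(u)$ for all $\beta>0$, then for every $t\in(0,1]$,*
$$\mathbf E\|\hat\theta_t-\theta\|^2\le(1-t)^2\|\theta\|^2+(2t-t^2)\Big[\mathbf E\min_u\big\{\|\hat\theta_0-u\|^2+a\sigma^2p(u)\big\}-\sigma^2\operatorname{tr}\Sigma\Big]. \tag{1.4}$$

Let $\mathcal V$ be any collection of linear subspaces of $\mathbb R^n$ containing $\{0\}$, and let $P_V$ be the orthogonal projection onto $V$. We identify a penalty $p(V)$, $V\in\mathcal V$, with the lower semicontinuous envelope of $u\mapsto\inf\{p(V):u\in V\}$. Passing to the envelope does not change the supremum in (1.2). Taking $u=P_V\hat\theta_0$ in (1.4) gives
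$$\mathbf E\|\hat\theta_t-\theta\|^2\le\inf_{V\in\mathcal V}\Big\{\mathbf E\|tP_V\hat\theta_0-\theta\|^2+2t\sigma^2\big[p(V)-\operatorname{tr}(P_V\Sigma)\big]\Big\}. \tag{1.5}$$

We now turn to the model (1.1).

**Definition 2.** The family $\mathcal H(\mathcal V)$ consists of all symmetric matrices $0\preceq H\preceq I$ such that, for every $h\in(0,1]$, the eigenvectors of $H$ with eigenvalues at least $h$ span a member of $\mathcal V$. The oracle risk is
$$r(\mu)=\inf_{H\in\mathcal H(\mathcal V)}\mathbf E\|Hy-\mu\|^2 .$$

A nested collection gives the monotone filters in a fixed basis. If $\mathcal V$ consists of the spans of the lowest eigenvectors of $\Sigma^{1/2}B\Sigma^{1/2}$, with $B$ ranging over an arbitrary set, the oracle chooses the penalty matrix, the spectral regularization method and its parameter.

Let $U_D$ be the union of all $V\in\mathcal V$ with $\dim V\le D$. Its squared local Gaussian width is
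$$\omega(D)=\sup_x\Big(\mathbf E\sup_{u\in U_D,\ \|u-x\|\le1}\langle\xi,u-x\rangle\Big)^2,$$
where $x$ ranges over the points for which the inner set is nonempty. For a single subspace of dimension $D$, this lies between $D-1$ and $D$.

For $\varepsilon>0$, consider four remainders, with $d_V=\dim V$ and $0/0=0$:
$$\begin{aligned}
\Delta_1(\varepsilon)&=\sigma^{-2}\inf_{\hat\mu}\sup_{\mu\in\mathbb R^n}\big\{\mathbf E\|\hat\mu-\mu\|^2-(1+\varepsilon)r(\mu)\big\},\\
\Delta_2(\varepsilon)&=\sigma^{-2}\inf_{\hat\mu}\sup_{V\in\mathcal V}\sup_{\mu\in V}\Big\{\mathbf E\|\hat\mu-\mu\|^2-\frac{\sigma^2d_V\|\mu\|^2}{\sigma^2d_V+\|\mu\|^2}-\varepsilon\sigma^2d_V\Big\},\\
\Delta_3(\varepsilon)&=\max_{D=0,1,\ldots}\big\{\omega(D)-(1+\varepsilon)D\big\},\\
\Delta_4(\varepsilon)&=\sup_x\mathbf E\sup_{V\in\mathcal V}\big\{\|\xi\|^2-\operatorname{dist}^2(x+\xi,V)-(1+\varepsilon)d_V\big\}.
\end{aligned}$$
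The infima are over all estimators. The four quantities are finite, nonnegative, nonincreasing in $\varepsilon$ and independent of $\sigma$.

The first is the best possible remainder in an oracle inequality with leading constant $1+\varepsilon$. The second is the price of attaining the bound of Pinsker (1980) simultaneously over all centered balls in all $V\in\mathcal V$. The third is purely geometric. The fourth is the smallest constant that makes $(1+\varepsilon)d_V+\Delta_4$ a balanced penalty for $\Sigma=I$. Our main result says that they are equivalent.

**Theorem 2.** *There is an absolute constant $c\geq1$ such that for every $n$, every collection $\mathcal V$, every $\varepsilon\in(0,1/2]$ and all $i,j\in\{1,2,3,4\}$,*
$$\Delta_i(\varepsilon)\le\varepsilon^{-c}\big\{1+\Delta_j(\varepsilon^c)\big\}. \tag{1.6}$$

Several comments are in order.

1. Consider any class of collections, in spaces of any dimensions. By Theorem 2, an inequality
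$$\mathbf E\|\hat\mu-\mu\|^2\le(1+\varepsilon)r(\mu)+C(\varepsilon)\sigma^2,\qquad\mu\in\mathbb R^n,$$
is attainable for every $\varepsilon>0$, with $C(\varepsilon)$ common to the class, **if and only if**
$$\omega(D)\le(1+o(1))D,\qquad D\to\infty, \tag{1.7}$$
uniformly over the class. Necessity uses only the smoothers $tP_V$, $0\le t\le1$. Hence (1.7) is also the criterion for every subfamily of $\mathcal H(\mathcal V)$ containing them.

2. The quantity $\Delta_2$ involves only signals lying exactly in a model, and only scalar shrinkage. Nevertheless it controls $\Delta_1$. So exact minimax adaptation over balls is already as hard as matching the best smoother at every $\mu\in\mathbb R^n$.

3. If $U_D$ is covered by $N$ subspaces of dimension $D'$, Gaussian concentration gives $\omega(D)\le(\sqrt{D'}+\sqrt{2\log N})^2$. Thus (1.7) holds when $D'=D+o(D)$ and $\log N=o(D)$. This includes nested and subexponential collections. It also includes uncountable ones, since the covering subspaces need not belong to $\mathcal V$.

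   In contrast, (1.7) fails for $e^{\kappa D}$ mutually orthogonal subspaces of dimension $D$, for any $\kappa>0$, by Cramér's theorem for $\chi^2$ variables. The supremum over $x$ is essential: if $\mathcal V$ contains all lines through an open cone, however narrow, then $\omega(1)\ge n-1$.

4. Empirical risk minimization can fail where the oracle is attainable. Let $n=D+1$, $\sigma=1$ and $\|\mu\|=D$. Let $\mathcal V$ consist of $\{0\}$, one hyperplane $V_0$ at distance $\sqrt D$ from $\mu$, and all hyperplanes through the origin at distance $1.9\sqrt D$ from $\mu$. Then $\Delta_3\le1$ and $r(\mu)\le2D$.

   We have $\operatorname{dist}(y,V_0)=\sqrt D+O_{\mathbf P}(1)$. Turning the normal vector against $\xi$ gives a hyperplane of the second kind at distance $0.9\sqrt D+O_{\mathbf P}(1)$ from $y$. Hence least squares with any penalty depending only on the dimension has risk at least $(3.61-o(1))D$. In particular, the averaging in Theorem 1 cannot be omitted.

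5. Inequality (1.3) is an exact form of the rule "use twice the minimal penalty" of Birgé and Massart (2007), surveyed by Arlot (2019). It is an equality for a single subspace with $p(V)=\operatorname{tr}(P_V\Sigma)$. Conversely, if (1.3) is attainable by some estimator for all $\theta$ and $\sigma$, its right-hand side is nonnegative, so $2p$ is balanced.

   For $M$ fixed vectors and $\Sigma=I$, the penalty $2\log M$ is balanced, because for any $h_1,\ldots,h_M$,
$$\mathbf E\max_j\{2s\langle\xi,h_j\rangle-\|h_j\|^2\}\le2s^2\log\sum_j\mathbf Ee^{\langle\xi,h_j\rangle/s-\|h_j\|^2/(2s^2)}=2s^2\log M. \tag{1.8}$$
   In this case (1.3) returns the remainder $4\sigma^2\log M$ of exponential weighting [Leung and Barron (2006)].

6. For an arbitrary family of models $V_J=\operatorname{span}\{\psi_k:k\in J\}$, write $p(V_J)=\sum_{k\in J}\lambda^{-1}(k)+Q(J)$. The independent variables $\langle x+s\zeta,\psi_k\rangle^2$ are stochastically smallest at $x=0$. Hence (1.2) reduces to
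$$\mathbf E\max_J\Big\{\sum_{k\in J}\lambda^{-1}(k)[\xi^2(k)-1]-Q(J)\Big\}\le0 .$$
   Up to an additive constant in $Q$, this is the inequality solved for ordered families in Golubev (2010). By (1.5), it alone yields the bound $\min_J\{\mathbf E\|P_{V_J}\hat\theta_0-\theta\|^2+2\sigma^2Q(J)\}$, with no ordering and no further remainder. The price, relative to that paper, is the factor 2 in front of $Q$.

7. Theorem 2 concerns the prediction risk. For the estimation risk in ill-posed problems we prove only Theorem 1, and do not characterize when the ideal oracle is attainable. The exponent $c$ is not optimized. The estimator that bounds $\Delta_2$ is explicit, whereas the one that bounds $\Delta_1$ comes from a minimax argument.

## 2. Proofs

By scaling, we take $\sigma=1$ unless another noise level is specified. The letter $C$ denotes absolute constants.

### 2.1. Proof of Theorem 1

For $s\ge0$, put
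$$z_s=\theta+\zeta+\sqrt s\,\zeta',\qquad u_s=\hat u_{a+s}(z_s),\qquad\bar u_s=\mathbf E[u_s\mid\zeta],$$
$$q(s)=\mathbf Ep(u_s),\qquad k(s)=\mathbf E\langle\zeta,u_s\rangle .$$
Since $\mathbf E[\zeta\mid z_s]=(z_s-\theta)/(1+s)$, we have
$$\mathbf E\langle z_s-\theta,u_s\rangle=(1+s)k(s),\qquad\mathbf E\langle\sqrt s\,\zeta',u_s\rangle=sk(s).$$
Apply (1.2) conditionally on $\zeta$, with center $\bar u_s$ and noise $\sqrt s\,\zeta'$, and substitute $u=u_s$. This gives a lower bound for the gain from averaging:
$$\mathbf E\|u_s-\bar u_s\|^2\ge2sk(s)-sq(s). \tag{2.1}$$

Next, define
$$g(s)=\mathbf E\min_u\big\{\|u-\theta\|^2-2\sqrt{1+s}\,\langle\zeta,u-\theta\rangle+(a+s)p(u)\big\}.$$
As $z_s$ has the law of $\theta+\sqrt{1+s}\,\zeta$,
$$g=\mathbf E\|u_s-\theta\|^2-2(1+s)k+(a+s)q. \tag{2.2}$$
Comparison with a fixed point of finite penalty shows that every minimizer in the definition of $g$ satisfies
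$$\|u\|^2+(a+s)p(u)\le K(1+s)(1+\|\zeta\|^2),$$
with $K$ independent of $s$ and $\zeta$. So $g(s)=O(1+s)$, the functions $k,q$ are bounded, and the minimum is locally Lipschitz in $s$ with an integrable constant. Wherever this minimum is differentiable, its derivative is the partial derivative in $s$ at any minimizer. Therefore $g$ is locally absolutely continuous and
$$g'=q-k\quad\text{almost everywhere}. \tag{2.3}$$

For $t=1$ and $a=2$, relations (2.1)–(2.3) give
$$\mathbf E\|\bar u_s-\theta\|^2=\mathbf E\|u_s-\theta\|^2-\mathbf E\|u_s-\bar u_s\|^2\le g+2k-2q=g-2g'. \tag{2.4}$$

Now let $p$ be scale invariant and $t\in(0,1]$. Optimality of $u_s$ along its ray gives $\|u_s\|^2=\langle u_s,z_s\rangle$. With $v=\mathbf E\langle u_s,\theta\rangle$, this means $\mathbf E\|u_s\|^2=v+(1+s)k$. Hence, by (2.2) and (2.1),
$$v=\|\theta\|^2-g-(1+s)k+(a+s)q,\qquad\mathbf E\|\bar u_s\|^2\le v+(1-s)k+sq.$$
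Substitute these into $\|\theta\|^2-2tv+t^2\mathbf E\|\bar u_s\|^2$. Since $(2t-t^2)a=2t$, the coefficients of $k$ and $-q$ both equal $2t[1+(1-t)s]$. Thus
$$\mathbf E\|t\bar u_s-\theta\|^2\le(1-t)^2\|\theta\|^2+(2t-t^2)\big\{g-a[1+(1-t)s]g'\big\}. \tag{2.5}$$
For $t=1$ this is (2.4), which did not use scale invariance.

Let $G(s)=\mathbf P(\tau>s)$. It is exponential for $t=1$, and of order $s^{-(2-t)/(2-2t)}$ for $t<1$. In both cases $\mathbf E\tau<\infty$ and $G(s)g(s)\to0$. The density of $\tau$ is $G(s)/\{a[1+(1-t)s]\}$. So the expression in braces in (2.5), integrated against this density, equals
$$-\int_0^\infty(Gg)'(s)\,ds=g(0)=\mathbf E\min_u\{\|\hat\theta_0-u\|^2+ap(u)\}-\operatorname{tr}\Sigma .$$
Jensen's inequality completes the proof. $\square$

### 2.2. Bayes risks and mutual information

Write $\operatorname{mmse}(X\mid Z)=\mathbf E\|X-\mathbf E[X\mid Z]\|^2$, and let $I(\cdot\,;\cdot)$ denote mutual information. We use the data processing inequality, and the bound $I(S;W_1,W_2)\le I(S;W_1)+I(S;W_2)$ for $W_1,W_2$ conditionally independent given $S$. Three further standard facts are needed.

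First, by the Donsker–Varadhan inequality, for integrable $f(X,W)$,
$$\mathbf Ee^{f(X,w)}\le1\ \text{ for every fixed }w\quad\Longrightarrow\quad\mathbf Ef(X,W)\le I(X;W). \tag{2.6}$$

Second, let $\varphi_w$ be $\ell_w$-Lipschitz with $\mathbf E\varphi_w(\xi)=0$. By Gaussian concentration, (2.6) applies to $\beta\varphi_w-\beta^2\ell_w^2/2$. Optimizing in $\beta>0$ gives, as in Russo and Zou (2016),
$$\mathbf E\varphi_W(\xi)\le\big\{2I(\xi;W)\,\mathbf E\ell_W^2\big\}^{1/2}. \tag{2.7}$$

Third, for a square integrable random vector $X$, write $X_t=\sqrt t\,X+\xi'$ with independent standard Gaussian $\xi'$. The identity of Guo, Shamai and Verdú (2005) states that
$$I(X;X_t)=\frac12\int_0^t\operatorname{mmse}(X\mid X_s)\,ds. \tag{2.8}$$
If $S$ takes finitely many values and $\xi'$ is independent of $(S,X)$, subtracting the same identity conditioned on $S$ yields
$$I(S;X_t)=\frac12\int_0^t\big[\operatorname{mmse}(X\mid X_s)-\operatorname{mmse}(X\mid X_s,S)\big]ds. \tag{2.9}$$

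The next lemma is a Bayesian counterpart of the aggregation bounds for affine estimators in Dalalyan and Salmon (2012) and Bellec (2018).

**Lemma 1.** *Let $y=\mu+\sigma\xi$, with $\xi$ independent of the random pair $(\mu,W)$. Let $\tilde\mu=H_Wy+b_W$, where $0\preceq H_W\preceq I$, and $\mu,b_W$ are square integrable. Then*
$$\operatorname{mmse}(\mu\mid y)\le\mathbf E\|\tilde\mu-\mu\|^2+25\sigma^2I(\mu;W).$$

*Proof.* Take $\sigma=1$. Draw $W'$ from the conditional law of $W$ given $y$, independently of everything else given $y$. Put $\tilde\mu'=H_{W'}y+b_{W'}$. Then
$$\mathbf E\big\|\mathbf E[\tilde\mu\mid y]-\mu\big\|^2=\mathbf E\|\tilde\mu'-\mu\|^2-\tfrac12\mathbf E\|\tilde\mu'-\tilde\mu\|^2 .$$
The pairs $(W,y)$ and $(W',y)$ have the same law. So $\mathbf E\|\tilde\mu'-y\|^2=\mathbf E\|\tilde\mu-y\|^2$, that is,
$$\mathbf E\|\tilde\mu'-\mu\|^2=\mathbf E\|\tilde\mu-\mu\|^2+2\mathbf E\langle\xi,\tilde\mu'-\tilde\mu\rangle .$$
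Write $\tilde\mu'-\tilde\mu=B\xi+h$, where $B=H_{W'}-H_W$ and $h$ is a function of $(\mu,W,W')$. Since $\mathbf E\operatorname{tr}B=0$, we get $\operatorname{mmse}(\mu\mid y)\le\mathbf E\|\tilde\mu-\mu\|^2+\mathbf Ef$ with
$$f=2\langle\xi,B\xi+h\rangle-2\operatorname{tr}B-\tfrac12\|B\xi+h\|^2 .$$

Fix $B$ and $h$. Let $\beta_k\in[-1,1]$ be the eigenvalues of $B$, and $h_k$ the corresponding coordinates of $h$. Put $\nu=1/25$ and $z_k=\nu(4\beta_k-\beta_k^2)$, so that $|z_k|\le|\beta_k|/5$. A Gaussian integration gives
$$\log\mathbf Ee^{\nu f}=\sum_k\Big[-\frac{\log(1-z_k)}2-2\nu\beta_k\Big]+\sum_k\frac{h_k^2}{2}\Big[\frac{\nu^2(2-\beta_k)^2}{1-z_k}-\nu\Big].$$
Every bracket is nonpositive; for the first sum, use $-\log(1-z_k)\le z_k+z_k^2$. By (2.6),
$$\nu\,\mathbf Ef\le I(\mu,W,\xi;W')=I(y;W')=I(y;W)\le I(\mu;W).\qquad\square$$

We also need a classical form of the minimax theorem.

**Lemma 2.** *Let $\phi:\mathbb R^n\to\mathbb R$. Suppose that in (1.1), $\operatorname{mmse}(\mu\mid y)\le\mathbf E\phi(\mu)$ for every finitely supported prior. Then some estimator has risk at most $\phi(\mu)$ at every $\mu\in\mathbb R^n$.*

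*Proof.* Take a finite set $T\ni0$ and $\eta>0$. The vectors in $\mathbb R^T$ that dominate the risk of some estimator form a convex set. If it missed $\{v:v<\phi+\eta\text{ on }T\}$, a separating hyperplane would give a prior contradicting the assumption.

So the estimators with risk at most $\phi+\eta$ on $T$ form a nonempty subset of $L^2(\mathcal N(0,I);\mathbb R^n)$. It is convex, bounded and, by Fatou's lemma, closed. Hence it is weakly compact. As $T$ and $\eta$ vary, these sets have the finite intersection property, and so they have a common point. $\square$

### 2.3. Approximation by affine subspaces

The following lemma is the main step. It says that if exact adaptation over balls is possible, then any bounded part of $U_D$ can be approximated by affine subspaces that take much less than $D$ nats to describe.

**Lemma 3.** *Let $\delta\in(0,1/8]$ and $D>2\Delta_2(\delta/2)/\delta$. Let $S=(V,u)$ be a random pair taking finitely many values, with $u\in V\in\mathcal V$ and $d_V\le D$. Then*
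$$\operatorname{mmse}(u\mid u_t)\le2D/t,\qquad t>0. \tag{2.10}$$
*Moreover, for every $x\in\mathbb R^n$ one can draw, given $S$, a vector $z$ and a subspace $V'$ with the same marginal law as $V$, such that*
$$I(S;V',z)\le\gamma D,\qquad\mathbf E\operatorname{dist}^2(u,z+V')\le\gamma\,\mathbf E\|u-x\|^2,$$
*where $\gamma=C\delta^{1/3}\log(1/\delta)$.*

*Proof.* By the definition of $\Delta_2$, applied with $\sigma^2=1/t$, every square integrable random vector $X\in V$ satisfies
$$\operatorname{mmse}(X\mid X_t)\le\mathbf E\frac{d_V\|X\|^2}{d_V+t\|X\|^2}+\frac{\delta D}t\le\frac{\mathbf Ed_V+\delta D}t. \tag{2.11}$$
This proves (2.10). If $u=x$ almost surely, take $z=x$ and $V'$ independent of $S$. Otherwise, rescale $u$ and $x$ so that $\mathbf E\|u-x\|^2=D$. Put $\eta=\delta^{1/3}$ and $\ell=\log(1/\delta)$.

*Step 1: the direction $V'$.* Let $X=P_Vg$, with $g$ an independent standard Gaussian vector. Then $\operatorname{mmse}(X\mid X_t,V)=\mathbf Ed_V/(1+t)$. By (2.11) and Jensen's inequality given $V$, the quantity $\operatorname{mmse}(X\mid X_t)$ exceeds this by at most $\delta D/t$. The excess is also at most $tD$, because $\operatorname{mmse}(X\mid X_t)\le\mathbf Ed_V$. So (2.9) gives
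$$I(V;X_t)\le\frac D2\int_0^t\min\{s,\delta/s\}\,ds\le C\delta\ell D,\qquad t\le2/\eta. \tag{2.12}$$

Draw $V'$ from the conditional law of $V$ given $X_1$, independently of $S$ given $X_1$. Then $I(S;V')\le I(V;X_1)$. Let $q_V$ be the density of $\mathcal N(0,\Gamma_V)$, where $\Gamma_V=I+P_V$, and put
$$\rho(V,V')=-\log\int\sqrt{q_Vq_{V'}}=\frac12\log\det\frac{\Gamma_V+\Gamma_{V'}}2-\frac14\log\det(\Gamma_V\Gamma_{V'}).$$
On $\{I\preceq\Gamma\preceq2I\}$, the second derivative of $\log\det$ in a symmetric direction $B$ is at most $-\|B\|_{\rm HS}^2/4$. Hence $\rho(V,V')\ge\|P_V-P_{V'}\|_{\rm HS}^2/64$.

Following the affinity argument of Barron and Cover (1991), apply (2.6) to the variables $(V,X_1)$ and $V'$, with
$$f=\tfrac12\log\frac{q_{V'}(X_1)}{q_V(X_1)}+\rho(V,V').$$
The first term has mean zero, since $(V,X_1)$ and $(V',X_1)$ have the same law. Also $I(V,X_1;V')=I(V;X_1)$. Therefore
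$$\mathbf E\|P_V-P_{V'}\|_{\rm HS}^2\le64\,I(V;X_1)\le C\delta\ell D. \tag{2.13}$$

*Step 2: the shift $z$.* Using Gaussian vectors independent of those in Step 1, put
$$Z=u+\eta^{-1}P_Vg',\qquad z=\mathbf E[Z\mid Z_{1/\eta}].$$
Since $Z\in V$, inequality (2.11) gives $\mathbf E\|Z-z\|^2\le2\eta D$. Furthermore,
$$\operatorname{dist}(u,z+V')\le\|Z-z\|+\eta^{-1}\|(I-P_{V'})P_Vg'\| .$$
The vector $g'$ is independent of $(V,V')$. So, by (2.13),
$$\mathbf E\operatorname{dist}^2(u,z+V')\le4\eta D+C\eta^{-2}\delta\ell D\le C\eta\ell D .$$

It remains to bound $I(S;z)\le I(S;Z_{1/\eta})$. We have
$$\operatorname{mmse}(Z\mid Z_t,S)=\frac{\mathbf Ed_V}{t+\eta^2}\ge\frac{\mathbf Ed_V}t-\frac{\eta^2D}{t^2}.$$
Thus (2.9) and (2.11) yield
$$I(S;Z_{1/\eta})-I(S;Z_\eta)\le\frac D2\int_\eta^{1/\eta}\Big(\frac\delta t+\frac{\eta^2}{t^2}\Big)dt\le C\eta\ell D .$$
Finally, given $S$, the vector $\sqrt2Z_\eta$ has the law of the sum of the independent vectors $\sqrt{2\eta}\,u+\xi'$ and $\sqrt{2/\eta}\,P_Vg'+\xi''$. By (2.8) and (2.12),
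$$I(S;Z_\eta)\le\eta\,\mathbf E\|u-x\|^2+I(V;X_{2/\eta})\le C\eta\ell D .$$
Since $V'$ and $z$ are conditionally independent given $S$, the lemma follows. $\square$

### 2.4. Proof of Theorem 2

Write $\Delta_i\preccurlyeq\Delta_j$ if (1.6) holds with some absolute $c$. This relation is transitive. Below, $C_\varepsilon$ denotes quantities bounded by a fixed power of $1/\varepsilon$. By monotonicity, to prove $\Delta_i\preccurlyeq\Delta_j$ it suffices to show that
$$\Delta_i(C\varepsilon)\le C_\varepsilon\{1+\Delta_j(\varepsilon^c)\}$$
whenever $1/\varepsilon\ge2$ is an integer.

For $\mu\in V$, the best smoother $tP_V$ has $t=t_*=\|\mu\|^2/(d_V+\|\mu\|^2)$ and risk $t_*d_V\le d_V$. Hence $\Delta_2\le\Delta_1$. It therefore suffices to prove
$$\Delta_3\preccurlyeq\Delta_2,\qquad\Delta_4\preccurlyeq\Delta_3,\qquad\Delta_2\preccurlyeq\Delta_4,\qquad\Delta_1\preccurlyeq\Delta_2 .$$

**Step 1: $\Delta_3\preccurlyeq\Delta_2$.** We use chaining with mutual information [Asadi, Abbe and Verdú (2018)]. Widths have been compared with estimation risks up to constant factors by Pathak and Zhivotovskiy (2026). Lemma 3 allows us to keep the constant one.

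Let $\delta$ be so small that $\gamma<1$, and let $D>2\Delta_2(\delta/2)/\delta$ be an integer. Take a finite set $T\subset U_D$ contained in the unit ball centered at $x$. Let $u$ maximize $\langle\xi,u\rangle$ over $T$. Choose $V\in\mathcal V$ as a function of $u$, with $u\in V$ and $d_V\le D$.

Given $S=(V,u)$, draw $(V',z)$ as in Lemma 3, and draw observations $u_{t_j}$ with $t_j=4^jD$, $j\ge1$. These draws are conditionally independent of each other and of $\xi$. Put $m_j=\mathbf E[u\mid u_{t_j}]$. By (2.10) and (2.8),
$$\mathbf E\|u-m_j\|^2\le2\cdot4^{-j},\qquad I(S;m_j)\le\frac12\int_0^{t_j}\min\{1,2D/t\}\,dt\le2jD .$$
With $N=I-P_{V'}$ and any $k\ge1$, we have in $L^2$
$$u-x=P_{V'}(u-x)+N(z-x)+N(m_k-z)+\sum_{j\ge k}N(m_{j+1}-m_j).$$
Recall that $\mathbf E\|N(u-z)\|^2\le\gamma$. Applying (2.7) to each term, we obtain
$$\begin{aligned}
\mathbf E\langle\xi,P_{V'}(u-x)\rangle&\le\mathbf E\|P_{V'}\xi\|\le\sqrt D+\sqrt{2\gamma D},\\
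\mathbf E\langle\xi,N(z-x)\rangle&\le(1+\sqrt\gamma)\sqrt{2\gamma D},\\
\mathbf E\langle\xi,N(m_k-z)\rangle&\le C(2^{-k}+\sqrt\gamma)\sqrt{kD},\\
\mathbf E\langle\xi,N(m_{j+1}-m_j)\rangle&\le C2^{-j}\sqrt{jD}.
\end{aligned}$$
Choose $k=\lceil\log_4(1/\gamma)\rceil$, sum these bounds, and take the supremum over $T$ and $x$. This gives
$$\sqrt{\omega(D)}\le\sqrt D\,\big(1+C\sqrt{\gamma\log(e/\gamma)}\big).$$
If $\delta$ is a sufficiently high fixed power of $\varepsilon$, then $\omega(D)\le(1+\varepsilon)D$ for all integers $D>2\Delta_2(\delta/2)/\delta$. Since $\omega$ is nondecreasing, $\Delta_3(\varepsilon)\le2+4\Delta_2(\delta/2)/\delta$.

**Step 2: $\Delta_4\preccurlyeq\Delta_3$.** Fix $x$. For integers $D\ge0$ and $j\ge1$, let
$$M_{D,j}=j^{-1}\sup\{\langle\xi,u-x\rangle:u\in U_D,\ \|u-x\|\le j\},$$
omitting the pairs for which the set is empty. This is a 1-Lipschitz function of $\xi$. Its mean is at most $\sqrt{\omega(D)}$, because $U_D$ is a cone. By Gaussian concentration and the union bound, the variable
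$$Z=\sup_{D,j}\Big[M_{D,j}-\sqrt{\omega(D)}-2\sqrt{\log(j(D+1))}\Big]_+$$
satisfies $\mathbf P(Z>s)\le3e^{-s^2/2}$. Thus $\mathbf EZ^2\le6$.

Let $u\in V$, $D=d_V$ and $j=\lfloor\|u-x\|\rfloor+1$. With $b=\sqrt{\omega(D)}+2\sqrt{\log(D+1)}+Z$,
$$\begin{aligned}
2\langle\xi,u-x\rangle-\|u-x\|^2&\le2jb+4j\sqrt{\log j}-(j-1)^2\\
&\le2jb-(1-\varepsilon)j^2+C_\varepsilon\le\frac{b^2}{1-\varepsilon}+C_\varepsilon\\
&\le(1+C\varepsilon)D+C\Delta_3(\varepsilon)+C_\varepsilon(1+Z^2).
\end{aligned}$$
The maximum of the left-hand side over $u\in V$ is $\|\xi\|^2-\operatorname{dist}^2(x+\xi,V)$. Hence $\Delta_4(C\varepsilon)\le C\Delta_3(\varepsilon)+C_\varepsilon$.

**Step 3: $\Delta_2\preccurlyeq\Delta_4$.** By scaling, $p(V)=(1+\varepsilon)d_V+\Delta_4(\varepsilon)$ is balanced for $\Sigma=I$. As in Nemirovski (2000), split the data using an auxiliary standard Gaussian vector $g$. The vectors $y'=y+\sqrt\varepsilon\,g$ and $y''=y-g/\sqrt\varepsilon$ are independent observations of $\mu$, with noise variances $1+\varepsilon$ and $1+1/\varepsilon$.

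From $y'$, compute the estimators $\hat\mu_t$ of Theorem 1 for $t=\varepsilon,2\varepsilon,\ldots,1$. If $\mu\in V$ and $t_*\le t\le t_*+\varepsilon$, then (1.5) gives
$$\mathbf E\|\hat\mu_t-\mu\|^2\le(1-t)^2\|\mu\|^2+(1+\varepsilon)\big[t^2d_V+2\varepsilon d_V+2\Delta_4(\varepsilon)\big]\le t_*d_V+C\varepsilon d_V+3\Delta_4(\varepsilon).$$
Given $y'$, apply (1.3) to $y''$, with these $1/\varepsilon$ vectors as candidates. By (1.8), the resulting risk exceeds $\min_t\mathbf E\|\hat\mu_t-\mu\|^2$ by at most $4(1+1/\varepsilon)\log(1/\varepsilon)$. Averaging over $g$ does not increase it. Therefore $\Delta_2(C\varepsilon)\le3\Delta_4(\varepsilon)+C_\varepsilon$.

**Step 4: $\Delta_1\preccurlyeq\Delta_2$.** By Lemma 2, it is enough to bound $\operatorname{mmse}(\mu\mid y)$ for a random vector $\mu$ taking finitely many values. Let $\delta$ be a high power of $\varepsilon$, to be chosen below, and put $D_0=1+2\Delta_2(\delta/2)/\delta$. By Steps 1 and 2, we may assume that $\Delta_4(1/2)\le CD_0$ and $\gamma<1$.

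*Discretizing the oracle.* For each value of $\mu$, choose $H\in\mathcal H(\mathcal V)$ with risk at most $r(\mu)+1$. Put $M=\varepsilon^{-2}$. For $i=1,\ldots,M$, let $V_i\in\mathcal V$ be spanned by the eigenvectors of $H$ with eigenvalues at least $\min\{i/M,1-\varepsilon\}$. Write $d_i=\dim V_i$ and $H'=M^{-1}\sum_iP_{V_i}$.

An eigenvalue $h$ of $H$ becomes $h'=1$ if $h\ge1-\varepsilon$, and $h'=\lfloor Mh\rfloor/M$ otherwise. So $h'\le h/(1-\varepsilon)$ and $1-h'\le(1+\varepsilon)(1-h)$. The risk $R=R(\mu)$ of $H'$ therefore satisfies
$$R\le(1+C\varepsilon)(r(\mu)+1). \tag{2.14}$$
Since $V_1\supset\cdots\supset V_M$,
$$(I-H')^2=\sum_i\alpha_i(I-P_{V_i}),\qquad H'^2=\sum_i\beta_iP_{V_i}, \tag{2.15}$$
where $\beta_i=(2i-1)/M^2$ and $\alpha_i=\beta_{M+1-i}$. Both sets of weights sum to one. Consequently
$$R=\sum_i\big[\alpha_i\operatorname{dist}^2(\mu,V_i)+\beta_id_i\big],\qquad\operatorname{dist}^2(\mu,V_i)+d_i\le M^2R. \tag{2.16}$$

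Let $T=(d_1,\ldots,d_M)$. A nonnegative integer variable with mean $v$ has entropy at most $\log(e(1+v))$. Hence the entropy of $T$ is at most
$$M\log\big(e(1+M^2\mathbf ER)\big)\le\varepsilon\mathbf ER+C_\varepsilon. \tag{2.17}$$

*Localizing.* Let $y'=\mu+\xi'/\sqrt\varepsilon$ and $y''=\mu+\xi''/\sqrt{1-\varepsilon}$, with independent standard Gaussian noises. The statistic $\varepsilon y'+(1-\varepsilon)y''$ is sufficient and has the law of $y$ given $\mu$. So $\operatorname{mmse}(\mu\mid y)=\operatorname{mmse}(\mu\mid y',y'')$.

Let $x=x(y')$ be the estimator of Theorem 1 with $t=1$ and $p(V)=3d_V/2+\Delta_4(1/2)$. Put $u_i=P_{V_i}\mu$. By (1.5) and (2.16),
$$\mathbf E\|u_i-x\|^2\le2\mathbf E\operatorname{dist}^2(\mu,V_i)+2\mathbf E\|x-\mu\|^2\le C_\varepsilon(\mathbf ER+D_0).$$

*Replacing the models by affine subspaces.* Conditionally on $(y',T)$, apply Lemma 3 to $(V_i,u_i)$, with this $x$ and with $D=d_i+D_0$. Its construction depends measurably on the conditional law and on $x$. It produces an affine subspace $F_i$ of dimension $d_i$. Given $(\mu,y')$, draw the $F_i$ independently of each other and of $\xi''$. Put $W=(T,F_1,\ldots,F_M)$. Lemma 3 and (2.17) give
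$$\mathbf E\operatorname{dist}^2(u_i,F_i)\le C_\varepsilon\gamma(\mathbf ER+D_0), \tag{2.18}$$
$$I(\mu;W\mid y')\le\varepsilon\mathbf ER+C_\varepsilon+\gamma\sum_i(\mathbf Ed_i+D_0)\le(\varepsilon+C_\varepsilon\gamma)\mathbf ER+C_\varepsilon D_0. \tag{2.19}$$
None of the constants $C_\varepsilon$ here depends on $\delta$.

*Restoring the order.* The $F_i$ need not be nested, so we replace them by principal subspaces. Let $b$ and $\Gamma$ be the conditional mean and covariance of $\mu$ given $(y',W)$. Let $Q_i$ be the projection onto the first $d_i$ eigenvectors of $\Gamma$, ordered by decreasing eigenvalue. By the extremal property of principal components,
$$\operatorname{tr}[(I-Q_i)\Gamma]\le\mathbf E\big[\operatorname{dist}^2(\mu,F_i)\mid y',W\big].$$
Define
$$\tilde\mu=b+\frac1M\sum_iQ_i(y''-b).$$
The $Q_i$ are nested, so the identities (2.15) apply to them. Using also $\operatorname{dist}(\mu,F_i)\le\operatorname{dist}(\mu,V_i)+\operatorname{dist}(u_i,F_i)$, we get
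$$\mathbf E\|\tilde\mu-\mu\|^2\le\sum_i\Big[\alpha_i\mathbf E\operatorname{dist}^2(\mu,F_i)+\frac{\beta_i\mathbf Ed_i}{1-\varepsilon}\Big]\le(1+2\varepsilon)\mathbf ER+\frac2\varepsilon\max_i\mathbf E\operatorname{dist}^2(u_i,F_i).$$

Apply Lemma 1 to $y''$, conditionally on $y'$. Together with (2.18) and (2.19), it yields
$$\operatorname{mmse}(\mu\mid y)\le(1+C\varepsilon+C_\varepsilon\gamma)\mathbf ER+C_\varepsilon D_0 .$$
Choose $\delta$ to be a fixed power of $\varepsilon$ so high that $C_\varepsilon\gamma\le\varepsilon$. By (2.14),
$$\operatorname{mmse}(\mu\mid y)\le(1+C\varepsilon)\mathbf Er(\mu)+C_\varepsilon\{1+\Delta_2(\delta/2)\}$$
for every finitely supported prior. Lemma 2 now gives $\Delta_1(C\varepsilon)\le C_\varepsilon\{1+\Delta_2(\delta/2)\}$, and the theorem is proved. $\square$
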